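# Renormalization-group flow of the two-dimensional stirred fluid at arbitrary bare coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** The running viscosity of a two-dimensional incompressible fluid with local random forcing (model A of Forster, Nelson, and Stephen) is studied without assuming a small bare coupling. The exact Green–Kubo viscosity is proved to obey the perturbative renormalization-group equation at long times, to every order and for every positive bare viscosity. The two-loop term is evaluated in closed form: $\beta(g)=g^3/32\pi-\kappa g^5/2048\pi^2+O(g^7)$, with $\kappa=\frac{79}{2}-135\ln\frac43=0.66292\ldots$. This corrects the value $\kappa=1$ reported by Mayo and agrees with a numerical evaluation by Honkonen, Kabrits, and Kompaniets. The proof introduces spectral gaps, below which the fluid is weakly coupled, and removes them by inclusion and exclusion. The squared viscosity is found to grow like a logarithm plus a universal multiple of an iterated logarithm.

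## I. Introduction

In two dimensions, thermal fluctuations make the viscosity of a fluid depend on the scale of observation. Forster, Nelson, and Stephen (FNS) [1] described this effect by a one-loop renormalization-group (RG) flow, in which the dimensionless coupling $g$ slowly decreases and the viscosity grows as the square root of a logarithm. Mayo [2] extended the calculation to two loops. In the notation

$$\beta(g)=\frac{g^3}{32\pi}-\kappa\,\frac{g^5}{2048\pi^2}+O(g^7),\tag{1}$$

he inferred $\kappa=1$ from a Monte Carlo integration, and used this value to support a conjecture about the inverse energy cascade.

Two questions arise. One is the exact value of $\kappa$. Honkonen, Kabrits, and Kompaniets [3] (see also [4]) computed the two-loop flow of a larger model numerically, and their result, restricted to local forcing, disagrees with Mayo's. The other is whether the series describes the actual fluid. Its coefficients cannot show that a strongly coupled fluid ever reaches weak coupling, and they give no bound on the remainder.

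We answer both. For every bare coupling, the perturbative $\beta$ function is the asymptotic expansion, to all orders, of the exact infrared flow of the Green–Kubo viscosity. Its two-loop coefficient is

$$\kappa=\frac{79}{2}-135\ln\frac43 .\tag{2}$$

The closest rigorous work on this fluid [5,6] treats a limit in which the bare coupling vanishes logarithmically. In that limit Kotitsas, Romito, Yang, and Zhu [6] obtain the square-root law of the one-loop flow. Recent simulations are likewise compared with that flow [7]. At fixed coupling, leading logarithmic laws have been proved for the Burgers equation [8] and for a particle in a random incompressible flow [9]. Our starting point is the operator recursion of Landim, Quastel, Salmhofer, and Yau [10], with alternating bounds of the kind developed in Refs. [11,12]. We also borrow the use of iterated differences from cluster expansions in homogenization [13].

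The main obstacle is that the strongly coupled short scales are not separated from the long ones. We create a separation by heavily damping a narrow band of intermediate scales. The short scales then act on the long ones only through a large eddy viscosity, and perturbation theory applies with a controlled remainder. Such a gap changes the fluid. However, the original fluid can be recovered, to any required power of the logarithm, from an alternating sum over fluids that each contain at least one gap.

Section II defines the model and states the result. Section III establishes nonperturbative bounds and the effect of a gap. Section IV derives the perturbative flow, computes $\kappa$, and examines the disagreement with Ref. [2]. Section V removes the gaps, and Sec. VI discusses the consequences.

## II. Framework

### A. Running viscosity

We consider the divergence-free velocity field satisfying

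$$\partial_t\mathbf v+P_\perp\theta\big[(\theta\mathbf v\cdot\nabla)\theta\mathbf v\big]=\nu\nabla^2\mathbf v+\mathbf f .$$

Here $P_\perp$ is the transverse projector, and $\mathbf f$ is a transverse Gaussian force, white in time, with spectrum $2\nu Tk^2$. The cutoff $\theta(k)\in[0,1]$ is a radial Lipschitz Fourier multiplier, equal to $1$ for $k\le\Lambda/2$ and to $0$ for $k\ge\Lambda$. Transverse white noise of variance $T$ is stationary. In this state the Green–Kubo viscosity is

$$F=\nu+\frac1T\int_0^\infty dt\,e^{-\lambda t}\int d^2x\,\langle\sigma_{12}(t,\mathbf x)\,\sigma_{12}(0,\mathbf 0)\rangle,\tag{3}$$

where $\sigma_{12}=(\theta v_1)(\theta v_2)$ and the plane is approached through large periodic boxes. We choose units with $\Lambda=1$ and $T=32\pi$, and put $y=\ln(1/\lambda)$.

**Theorem.** There are numbers $c_0=1$, $c_1=1-\kappa$, $c_2,\ldots$, independent of $\nu$ and $\theta$, such that for every $\nu>0$ and every integer $R\ge0$,

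$$\frac{d}{dy}\frac{F^2}{2}=\sum_{r=0}^{R}c_rF^{-2r}+O(y^{-R-1})\qquad(y\to\infty).\tag{4}$$

The constant $\kappa$ is given by Eq. (2).

To recover the usual notation, define the running coupling and wavenumber by $g^2=2T/F^2$ and $\mu^2=\lambda/F$. This normalization of $g$ matches Ref. [2]. If $\gamma$ denotes the left-hand side of Eq. (4), then

$$\beta\equiv\mu\frac{dg}{d\mu}=\frac{2g\gamma}{F^2+\gamma},\qquad F^2=\frac{64\pi}{g^2}.\tag{5}$$

The theorem gives a complete asymptotic series for this quantity, beginning with Eq. (1).

### B. Operator representation

Expand observables in Wick polynomials of the vorticity modes divided by $k$. A polynomial of degree $n$ has a symmetric kernel $\psi(\mathbf k_1,\ldots,\mathbf k_n)$, which we call an $n$-particle state. The total wavevector is conserved, and we use the $L^2$ inner product at fixed total wavevector. The generator of the dynamics has the standard form [5,6] $-\nu E+B-B^*$, where $E=\sum_ik_i^2$ and, up to an immaterial overall sign,

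$$(B\psi)(\mathbf k_1,\ldots,\mathbf k_{n+1})=\sqrt{\frac{8}{\pi(n+1)}}\sum_{i<j}V(\mathbf k_i,\mathbf k_j)\,\psi(\mathbf k_i+\mathbf k_j,\ldots).\tag{6}$$

The last dots denote the other $n-1$ wavevectors, and $\sqrt{8/\pi}=\sqrt T/2\pi$. The vorticity equation gives

$$V(\mathbf p,\mathbf q)=\frac{(\mathbf p\times\mathbf q)(p^2-q^2)}{pqk}\,\theta(p)\theta(q)\theta(k),\qquad \mathbf k=\mathbf p+\mathbf q.\tag{7}$$

The fraction equals $k\sin(\phi_p+\phi_q)$, with signed angles measured from $\mathbf k$. In particular $|V|\le k$.

The stress at wavevector $\mathbf k$ is the two-particle state $\sigma^{\mathbf k}=2V/(\sqrt\pi\,k)$. Its limit as $\mathbf k\to0$ along a fixed axis is $\sigma=-(2/\sqrt\pi)\,\theta^2\sin2\phi_p$.

We allow a general damping $S=\nu E+U(E)$ with $U>0$, and define

$$K_n=S+B^*K_{n+1}^{-1}B,\qquad F[U]=\nu+\langle\sigma,K_2^{-1}\sigma\rangle.\tag{8}$$

The recursion is closed by specifying $K_N\ge S$ at some level $N$. Equivalently, $F[U]=\nu+\langle\sigma,\mathcal L^{-1}\sigma\rangle$, where $\mathcal L=S-B+B^*$ on levels $2,\ldots,N$, with $S$ replaced by $K_N$ on the last level.

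The physical case is $U=\lambda$. In a box, the closure $K_N=S$ bounds Eq. (3) from above for even $N$ and from below for odd $N$ [10,12]. At fixed $N$ and $\lambda$, the wavevector sums tend to the integrals used here. Section III B shows that the two bounds merge.

### C. One-loop estimates

When a particle $\mathbf k$ splits into $\mathbf p,\mathbf q=\frac12\mathbf k\pm\mathbf u$, the value of $E$ becomes

$$E'=E-\tfrac12k^2+2u^2\ge\tfrac12E,\qquad d^2p=\tfrac14\,dE'\,d\phi .$$

Let $B'$ have the form (6) with a vertex bounded by $k\chi$, where $\chi$ may depend on all the wavevectors. The Cauchy–Schwarz inequality in the sum over pairs gives, for any function $f\ge0$,

$$B'^*f(E)B'\le Cn^2\sum_ik_i^2\int d^2p\,\chi^2f(E').\tag{9}$$

We also need a sharper estimate. For any function $0\le w(E)\le1$ and $n\ge2$,

$$\pm\left[B^*\frac wEB-E\int_{\min(E,1)}^1w(E')\frac{dE'}{E'}\right]\le C\,(n\ln n)\,E.\tag{10}$$

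To prove it, write $B=B_>+B_<$ according to whether $u^2\ge4E$. In $B_>\psi$ the daughters are the two largest wavevectors, so different terms of Eq. (6) have disjoint supports. Hence $B_>^*(w/E)B_>$ is multiplication by

$$\frac4\pi\sum_i\int_{u^2\ge4E}d^2p\,V^2\,\frac{w(E')}{E'} .$$

Away from the cutoff, $V^2=k_i^2[\sin^22\phi+O(k_i/u)]$. This gives the integral term of Eq. (10) with error $O(E)$.

For $B_<$ we have $E'\le9E$, and symmetry gives

$$|\langle\psi',B_<\psi\rangle|\le Cn^{3/2}\int_{u^2<4E}|\psi'(\mathbf p,\mathbf q,\ldots)|\,k\,|\psi(\mathbf k,\ldots)|.$$

Following the weighted estimates of Ref. [14], apply Cauchy–Schwarz with weight $p^2+q^2+E'/n$. The weighted integral of $|\psi'|^2$ is at most $3\langle\psi',E\psi'\rangle/n$. The reciprocal weight integrates over $\mathbf p$ to at most $C\ln n$, and $\|k_1\psi\|^2=\langle\psi,E\psi\rangle/n$. Therefore $B_<^*E^{-1}B_<\le C(n\ln n)E$.

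For the cross term, divide the support of $B_>\psi$ into the shells $2^j\le u^2/E<2^{j+1}$. On each shell $\|E^{-1/2}B_>\psi\|^2\le C\langle\psi,E\psi\rangle$. Every term of $B_<\psi$ on that shell has a daughter with $p^2\le2^{-j}E'$, so Eq. (9) bounds the corresponding squared norm by $Cn^22^{-j}\langle\psi,E\psi\rangle$. Summing the products of the norms gives $Cn\langle\psi,E\psi\rangle$, and Eq. (10) follows.

## III. General properties

Fix $\nu>0$. Let $\ell$ be large, and set

$$N=\lceil(\ln\ell)^5\rceil,\qquad W=\ell^{1/3}.$$

We call $U$ *admissible* if $e^{-\ell}\le U\le e^{-\ell+5W}$. Constants $C,c>0$ are independent of $\ell$ and may change from line to line. The notation $O(\ell^{-\infty})$ means smaller than every power of $1/\ell$. For admissible $U$, Eq. (9) and direct integration give

$$\|S^{-1/2}BS^{-1/2}\|^2\le CN^2\ell,\qquad\|S^{-1/2}\sigma\|^2\le C\ell.\tag{11}$$

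### A. Bounds on the damping

Put $\alpha=\nu/2$ and $A=C_0N\ln N$, with $C_0$ sufficiently large. Define

$$z(E)=\min\{\max(0,-\ln E),\ell\},\qquad x(E)=\Big(1+\frac{2z}{\alpha A}\Big)^{1/2}.$$

For admissible $U$ and any total wavevector, we claim that

$$U+\tfrac12\alpha xE\le K_n\le U+2AxE\tag{12}$$

whenever the closure lies at a level $N'\le N$ that is at least $d=2\lceil\log_2\ell\rceil$ above $n$. For the *absorbing closure* $K_{N'}=S+\alpha xE$, the claim holds at every level.

For $t\ge1$ let

$$a_t=\frac{\alpha x}{1+x/t},\qquad b_t=Ax(1+x/t).$$

Since $dz=\alpha Ax\,dx$, integration and Jensen's inequality give

$$\int_0^z\frac{dz}{a_t}\le b_{2t}-A,\qquad\int_0^z\frac{dz}{b_t}\ge a_{2t}-\alpha.$$

Suppose $K_{n+1}\ge U+a_tE$. Apply Eq. (10), rescaled, to $w=(a_t+U/E)^{-1}\le2/\alpha$. The range $E'<e^{-\ell}$ contributes at most $1$, so

$$K_n\le U+\big(b_{2t}-A+\nu+1+C\alpha^{-1}N\ln N\big)E\le U+b_{2t}E.$$

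Suppose instead that $K_{n+1}\le U+b_tE$, and take $w=(b_t+U/E)^{-1}\le1/A$. The presence of $U$ reduces the $z$ integral by at most $A^{-2}$ on $z<\ell-5W$, and by at most $CW/\sqrt\ell$ on the remaining range. Thus

$$K_n\ge U+\big(a_{2t}+\nu-\alpha-CA^{-1}N\ln N-o(1)\big)E\ge U+a_{2t}E.$$

At every level $K_n\ge S\ge U+a_1E$. Starting from this bound and taking $d-1$ or $d$ steps makes $t$ exceed $x$, which proves Eq. (12). The absorbing closure satisfies both bounds with $t=\infty$, and these are preserved.

Inserting Eq. (12) in Eq. (8) yields

$$N^{-C}\sqrt\ell\le F[U]\le N^C\sqrt\ell.\tag{13}$$

With the absorbing closure we can also control the whole resolvent. Let $K=\bigoplus K_n$ and $Q=K^{-1/2}BK^{-1/2}$. By Eq. (8),

$$\mathcal L=K^{1/2}(1+Q^*)(1-Q)K^{1/2},\qquad\|Q\|\le1,\qquad Q^N=0.$$

In particular $\|(1-Q)^{-1}\|\le N$. With $D=U+xE$, it follows that

$$\|D^{-1/2}\mathcal LD^{-1/2}\|\le N^C,\qquad\|D^{1/2}\mathcal L^{-1}D^{1/2}\|\le N^C.\tag{14}$$

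### B. Independence of the closure

All closures with $S\le K_{N'}\le N^3\ell S$ and $N/2\le N'\le N$ give the same $F[U]$ up to $O(\ell^{-\infty})$. By Eq. (11), it suffices to show this for the closures they induce at $n_0=\lceil N/2\rceil$.

Set $f_2=K_2^{-1}\sigma$, $f_{n+1}=K_{n+1}^{-1}Bf_n$, and $q_n=\langle f_n,K_nf_n\rangle$. Then $q_2\le C\ell$, and

$$q_{n+1}=\langle f_n,(K_n-S)f_n\rangle\le q_n.$$

For two closures, repeated use of the resolvent identity gives

$$|F-F'|=|\langle f'_{n_0},(K_{n_0}-K'_{n_0})f_{n_0}\rangle|\le N^3\ell\sqrt{q_{n_0}q'_{n_0}}.\tag{15}$$

To show that $q_n$ decays, replace $K_{n+d}$ by $S+\zeta(K_{n+d}-S)$ and recompute $K_n$. Keeping $f_n$ fixed, let $q(\zeta)=\langle f_n,K_n(\zeta)f_n\rangle$. Because $d$ is even, $q(1)=q_n$ and $q'(1)=q_{n+d+1}$.

For $\zeta$ off the negative real axis, each operator in the recursion has numerical range bounded away from zero in a sector of opening $|\arg\zeta|$. Each inversion reflects that sector in the real axis. Thus $q$ is analytic on the cut plane and has $\operatorname{Im}q\ge0$ in the upper half-plane. By Eq. (12) it is positive and bounded for $\zeta>0$, with $q(\infty)/q(0)\le4A/\alpha$. Any such function has the Nevanlinna representation [15]

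$$q(\zeta)=q(0)+\int\frac{\zeta}{\zeta+s}\,d\varrho(s)$$

with a finite positive measure $\varrho$ on $(0,\infty)$. Write $q'(1)=\int[(1+s)^{-1}-(1+s)^{-2}]\,d\varrho$. Cauchy–Schwarz then gives

$$q'(1)\le\frac{[q(1)-q(0)][q(\infty)-q(1)]}{q(\infty)-q(0)}\le q(1)\left[1-\max\left(\frac{q(0)}{q(1)},\frac{q(1)}{q(\infty)}\right)\right].$$

(If $q$ is constant, then $q'(1)=0$.) Hence $q_{n+d+1}\le(1-\sqrt{\alpha/4A})\,q_n$, and

$$q_{n_0}\le C\ell\,e^{-cN/(d\sqrt A)}=O(\ell^{-\infty}).$$

Equation (15) proves the claim. The same estimate with $N\to\infty$ at fixed $\ell$ shows that the bounds on Eq. (3) merge. From now on we use the absorbing closure at level $N$.

### C. Decoupling across a gap

For small $\delta>0$, a *gap of mass $m$* is the additional damping

$$G_m(E)=\min\{m,\ E^2/(\delta^2m)\}.$$

Its *window* is $\delta^3m<E\le m/\delta$. Outside the window, $G_m\le\delta E$.

The fluid below a gap will be compared with a *reference model*, defined by $\theta=1$ and $U=\lambda+E^2/E_0$. By scaling, the perturbation series of that model is

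$$F=\nu\sum_{r\ge0}Z_r(L)\,\nu^{-2r},\qquad L=\ln\frac{\nu^2E_0}{\lambda},\qquad Z_0=1.\tag{16}$$

Equation (9) gives $Z_r=O(L^r)$ for $L\ge1$. The same holds for all derivatives of $Z_r$, since $\lambda\partial_\lambda$ only inserts factors $\lambda/S\le1$.

Now let $U=\lambda+G_m+U_1$, where $\lambda\le\delta^3m$ and $U_1$ is a sum of a bounded number of gaps whose windows lie above that of $G_m$. Assume that $U$ and $m+U_1$ are admissible, and take $\delta=\exp(-N^{C_1})$ with $C_1$ sufficiently large. We claim that for every fixed $R$,

$$F[U]=\nu'\sum_{r=0}^RZ_r(L)\,\nu'^{-2r}+O\big(\nu'(L/\nu'^2)^{R+1}\big),\tag{17}$$

where

$$\nu'=F[m+U_1],\qquad L=\ln(\nu'^2\delta^2m/\lambda).$$

Note that $\nu'$ does not depend on $\lambda$. By Eq. (13), the expansion parameter $L/\nu'^2$ is at most $\ell^{-2/3+o(1)}$.

*Separation of scales.* Put $\eta=\delta^{1/4}$. Call a state *soft* if $E\le\delta m$ and *hard* otherwise. On hard states $S\ge m$. Call a particle *slow* if $k\le\eta\sqrt m$ and *fast* otherwise. Let $\chi(k)$ rise linearly from $0$ to $1$ between $\eta\sqrt m$ and $2\eta\sqrt m$.

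We make the following changes, with the adjoint changes in $B^*$. Each alters $S^{-1/2}\mathcal LS^{-1/2}$ or $S^{-1/2}\sigma$ by $O(\eta\ell^C)$. For the vertices this follows from Eq. (9).

1. Delete the part of $B$ leading from hard to soft states. Its initial states have $E\le2\delta m\le2\delta S$.
2. In transitions into hard states, multiply $V$ by $\chi(p)\chi(q)$. Do the same to the hard part of $\sigma$. On the affected region $\int d^2p/S\le C\eta^2$.
3. In transitions between hard states, also multiply $V$ by $\chi(k)$. The affected parents have $k^2\le4\eta^2S$.
4. Drop $U_1$ on soft states and $\lambda$ on hard states.
5. On hard states, omit the slow particles from the argument $E$ of $S$ and of the closure term. They contribute at most $N\eta^2m$ to $E$, while the $E$ derivatives of these functions are at most $C\ell S/m$.

The Hermitian part of $\mathcal L$ is at least $S$. By Eq. (11) and the resolvent identity, $F[U]$ therefore changes by $O(\eta\ell^C)$.

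*Elimination of hard states.* In the modified operator, a hard state is reached from a soft one when a particle $\mathbf k$ splits into two fast particles. The slow particles are then inert. The fast cluster evolves with damping $\nu E+m+U_1$ and conserves its total wavevector. Since $k\le\eta^2\sqrt m$, it cannot merge into a single fast particle, and it can return only by recreating $\mathbf k$.

Eliminating the hard states thus adds exactly

$$\sum_ik_i^2\,\Sigma_n(\mathbf k_i),\qquad\Sigma_n(\mathbf k)=\langle\sigma^{\mathbf k}_\chi,\mathcal L_\chi^{-1}\sigma^{\mathbf k}_\chi\rangle\ge0,$$

to the damping of a soft $n$-particle state. The subscript $\chi$ indicates the inserted cutoffs, and the cluster operator $\mathcal L_\chi$ is closed at level $N-n+1$. (For $n=N$ there is no added term.) The hard part of the source has no slow spectator. It is disconnected from the soft states and adds $\Sigma_1(0)$ to $F$.

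*Dependence on the wavevector.* For fixed $n$ we next show that

$$\Sigma_n(\mathbf k)=\nu'-\nu+O(\ell^{-\infty})\qquad(k\le\eta^2\sqrt m).\tag{18}$$

At $k=0$ this follows from isotropy and Sec. III B, after removing $\chi$ as in steps 2 and 3.

For other $k$, let $\mathcal X=D^{-1/2}\mathcal L_\chi D^{-1/2}$ with $D=m+U_1+xE$. The same steps show that Eq. (14) survives the insertion of $\chi$. Hence $\|\mathcal X\|$ and $\|\mathcal X^{-1}\|$ are at most some $\Gamma=N^C$, and

$$\mathcal X^{-1}=\Gamma^{-2}\sum_{s\ge0}(1-\Gamma^{-2}\mathcal X^*\mathcal X)^s\mathcal X^*.$$

Stopping at $s=\lceil N\Gamma^4\rceil$ produces an error $O(\ell^{-\infty})$ in $\Sigma_n$. What remains is a finite sum of connected time-ordered diagrams, each with at most $N^C$ vertices.

Route $\mathbf k$ along one path through each diagram, and differentiate with respect to $k$ at fixed direction and fixed loop wavevectors. Every line has wavenumber at least $\eta\sqrt m$. The functions of $E$ have logarithmic derivatives $O(1/E)$, and $|\partial_kE|\le2\sqrt{NE}$. By Eq. (7), the gradient of a vertex is bounded by its parent wavenumber times $C/(\eta\sqrt m)$.

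The differentiated integrand is therefore bounded by $N^C/(\eta\sqrt m)$ times a positive integrand, in which each vertex is replaced on its support by its parent wavenumber and each source by a constant. These positive diagrams sum to matrix elements of products of operators covered by Eq. (9). Their total is at most $(CN^2\ell)^{N^C}\le e^{N^{C'}}$, with $C'$ independent of $C_1$. Integrating the derivative from $0$ to $k$ gives at most $\eta N^Ce^{N^{C'}}$. Taking $C_1$ large proves Eq. (18).

*Expansion.* Up to $O(\ell^{-\infty})$, the soft levels $n\le R+2$ now have damping

$$S'=\nu'E+\lambda+E^2/(\delta^2m),$$

and the higher levels only add a nonnegative operator to $K_{R+2}$. On the retained levels, Eq. (9) gives $\|S'^{-1/2}BS'^{-1/2}\|^2\le CL/\nu'^2$. Each step of the recursion (8) therefore gains one factor $L/\nu'^2$ in accuracy, and $\|S'^{-1/2}\sigma\|^2\le CL/\nu'$. Finally, the restriction to soft states may be dropped from the coefficients, because $\nu'E/S'\le\nu'\delta^2m/E$ for $E>\delta m$. This proves Eq. (17).

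The same argument applies order by order to gaps inserted in the reference model itself, with its $E^2$ regulator included in $U_1$. Only finitely many levels and diagrams then occur, so neither a closure nor the series for $\mathcal X^{-1}$ is needed. The identity (17) holds between formal series, with an error in each coefficient bounded by $\delta^{1/4}$ times a power of the total logarithmic range.

## IV. Two-loop renormalization

### A. Perturbative flow

Reversion of the series (16) defines functions $\gamma_r(L)$ through the formal identity

$$\partial_y(F^2/2)=\sum_{r\ge0}\gamma_r(L)F^{-2r}.$$

We show that for each $r$ there is a constant $c_r$ such that

$$\gamma_r(L)=c_r+O(e^{-cL}),\tag{19}$$

with $c>0$ depending on $r$. These are the constants in the theorem.

All the coefficients involved have polynomially bounded derivatives. An exponentially small error therefore remains exponentially small on differentiation, by the interpolation inequality on a unit interval,

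$$\sup|\psi'|\le C\big[\sup|\psi|+(\sup|\psi|\,\sup|\psi''|)^{1/2}\big].\tag{20}$$

Assume Eq. (19) for indices below $r$, and write $h=\nu^{-2}$. Take a set $J$ of gaps with adjacent disjoint windows and masses $m_1>m_2>\cdots$. For $I\subset J$ consider

$$S_I=\nu\Big(E+e^{-L}+E^2+\sum_{i\in I}G_{m_i}\Big).$$

Put $L_i=L+\ln(\delta^2m_i)$. With $\delta=e^{-c'L}$ and $c'$ small enough, depending on $|J|$, we may choose any $L_1\in[L/3,2L/3]$ and have all $L_i\ge L/4$.

Let $\Omega_I$ be the coefficient of $h^r$ in

$$\partial_y(F_I^2/2)-\sum_{s<r}c_sF_I^{-2s}.$$

In the rest of this argument we neglect exponentially small terms. The induction hypothesis gives $\Omega_\varnothing=\gamma_r(L)$. For nonempty $I$, apply Sec. III C at its lowest gap $i$. The result is a reference model with viscosity $\nu[1+O(h)]$, independent of $y$, and with logarithmic range $L_i+O(h)$. Hence $\Omega_I=\gamma_r(L_i)$.

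Each gap may be set to zero outside its window, at a cost $O(\delta L^C)$. A propagator then depends on at most one gap. Now $\Omega_I$ is a sum of integrals of products of propagators, with the number of factors bounded in terms of $r$. If $|J|$ exceeds that bound, the integrand at every point is independent of some gap. It follows that

$$\sum_{I\subset J}(-1)^{|I|}\Omega_I=0.$$

Terms whose lowest gap is not $m_1$ cancel in pairs, leaving $\gamma_r(L)=\gamma_r(L_1)$. The oscillation of $\gamma_r$ on $[L/3,2L/3]$ is thus exponentially small, which proves Eq. (19).

### B. Analytic calculation

After rescaling $E$, the reference model has $S^{-1}=w/(\nu E)$ with

$$w(E)=(1+e^{-L}/E+E)^{-1}.$$

Let $\Phi(E)=\int_E^\infty w\,dE'/E'$. Then $Z_1=\Phi(0)=L+o(1)$, so $c_0=1$. The next coefficient is

$$-Z_2=\langle B\psi,(w/E)B\psi\rangle,\qquad\psi=(w/E)\sigma .$$

The three intermediate wavevectors form a triangle. Write their squares as $sa,sb,sc$ with $a+b+c=1$, and set

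$$\Delta=2(ab+bc+ca)-a^2-b^2-c^2=4(\mathbf k_1\times\mathbf k_2)^2/s^2.$$

After averaging over orientations, the measure $d^2k_1\,d^2k_2$ becomes $\pi s\,ds\,da\,db/\sqrt\Delta$. Equations (6) and (7) give

$$-Z_2=\int\frac{ds}{s}\,w(s)\int_{\Delta>0}\frac{\sqrt\Delta\,da\,db}{3\pi abc}\,\big|z_aw(2sa)+z_bw(2sb)+z_cw(2sc)\big|^2,\tag{21}$$

where $z_a=e^{2i\phi_1}(c-b)/a$, and $z_b,z_c$ follow by cyclic permutation.

At fixed $a$, introduce

$$\xi=b-c,\qquad H=1-a,\qquad\tau=1-2a,\qquad\rho^2=a(2-3a).$$

Then $db=d\xi/2$, $\Delta=\rho^2-\xi^2$, and $\Pi\equiv4bc=H^2-\xi^2=\Delta+\tau^2$. The integrals $I_n=\int_{-\rho}^{\rho}\sqrt\Delta\,\Pi^{-n}d\xi$ are

$$I_0=\frac{\pi\rho^2}{2},\qquad I_1=\pi\Big(1-\frac{|\tau|}{H}\Big),\qquad I_2=\frac{\pi\rho^2}{2H^3|\tau|},\qquad I_3=\frac{3\tau^2+H^2}{4H^2\tau^2}\,I_2.$$

The last two follow by differentiating $I_1$ with respect to $H^2$ at fixed $\rho$.

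Apart from the factors $w$, the three squared terms in Eq. (21) have combined density in $a$ equal to

$$\frac{2(H^2I_1-I_0)}{\pi a^3}=\begin{cases}1/a,&0<a<\frac12,\\[2pt](2-3a)^2/a^3,&\frac12<a<\frac23.\end{cases}$$

The first range contributes exactly $\int w^2\Phi\,dE/E$. The density in the second range integrates to

$$9\ln\tfrac43-\tfrac52.\tag{22}$$

For the six cross terms we use

$$\operatorname{Re}z_b\bar z_c=\Big(1-\frac{4a\tau}{\Pi}\Big)\Big(1-\frac{2\tau^2}{\Pi}\Big).$$

Their combined density is

$$\frac{4}{\pi a}\big(I_1-2\tau I_2+8a\tau^3I_3\big)=\frac8a\,\mathbf 1_{a>1/2}+4\operatorname{sgn}(\tau)\,\Psi'(H),$$

where

$$\Psi(H)=-38\ln H-\frac{85}{H}+\frac{69}{2H^2}-\frac{8}{H^3}+\frac{3}{4H^4}.$$

Its integral is

$$8\ln\tfrac43+4\big[\Psi(1)-2\Psi(\tfrac12)+\Psi(\tfrac13)\big]=42-144\ln\tfrac43.\tag{23}$$

The sum of Eqs. (22) and (23) is the number $\kappa$ in Eq. (2).

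In these two contributions, every factor $w$ can be replaced by $w(s)$ at a cost $O(1)$. Indeed, $w$ has total variation at most $2$, so

$$\int|w(2sa)-w(s)|\,\frac{ds}{s}\le2|\ln2a|.$$

This logarithm is integrable against the cross terms: as $a\to0$, the measure in Eq. (21) has bounded density in $a$, while $z_a=O(a^{-1/2})$ and $z_b,z_c=O(1)$. Therefore

$$-Z_2=\int w^2\Phi\,\frac{dE}{E}+\kappa L+O(1).$$

We have $\int w\Phi\,dE/E=Z_1^2/2$ exactly. The measure $w(1-w)\,dE/E$ has asymptotically unit mass near $E=e^{-L}$ and near $E=1$, with exponential tails in $\ln E$. At these two places $\Phi$ is $L+O(1)$ and $O(1)$ respectively. Thus $\int w(1-w)\Phi\,dE/E=L+O(1)$, and

$$\tfrac12Z_1^2+Z_2=(1-\kappa)L+O(1).$$

The derivative of the left-hand side is $\gamma_1(L)$. Equation (19) now gives $c_1=1-\kappa$.

### C. Comparison with earlier values

For local forcing, Eq. (3.11) of Ref. [3] corresponds to $\kappa=1+2r_H$, where $r_H=-0.1685$ is the numerically computed constant called $r$ there. Equation (2) gives

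$$r_H=\tfrac{77}{4}-\tfrac{135}{2}\ln\tfrac43=-0.16854\ldots,$$

in agreement with all the quoted digits.

The discrepancy with Ref. [2] can be accounted for by a formal calculation in dimensional regularization, which is not used in our proof. That paper continues to $2-\epsilon$ dimensions while keeping cross products in a fixed plane. The one-loop pole in the damping is then proportional to $k_\parallel^2=k^2-k_\perp^2$. An isotropic counterterm leaves the insertion $-(2h/\epsilon)E^{-\epsilon/2}\nu k_\perp^2$ unsubtracted.

In the outer loop the angular weight is $k_\parallel^4$, for which the mean of $k_\perp^2/k^2$ is $-\epsilon/(6-\epsilon)$. The insertion therefore changes $F/\nu$ by

$$-\frac{h^2}{3}\int\frac{dE}{E}\,E^{-\epsilon},$$

which has the effect of replacing $\kappa$ by $\kappa+\frac13=0.99625\ldots$.

The coefficient extracted in Ref. [2] is $-3-X$, where $X$ is the integral evaluated there by Monte Carlo sampling. We thus expect $X=-3.99625\ldots$, and the reported value is $-3.995\pm0.005$. Its closeness to the integer $-4$ appears to be accidental.

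## V. Nonperturbative flow

### A. Removal of gaps

We return to the physical model, with $\delta=\exp(-N^{C_1})$ and $\ell-W\le y\le\ell$. Place $M=\ell^{1/3-o(1)}$ disjoint windows in the range

$$e^{-\ell+3W}\le E\le e^{-\ell+4W}.$$

Let $P_i$ project onto window $i$, and let $G_i$ be its gap, set to zero outside the window. This truncation changes the viscosities below by $O(\ell^{-\infty})$.

For a set $I$ of bounded size, let $\mathcal L_I$ and $F_I$ correspond to $U=\lambda+\sum_{i\in I}G_i$. Define

$$\Delta_JF=\sum_{I\subset J}(-1)^{|J\setminus I|}F_I.$$

We claim that for a uniformly chosen set $J$ of fixed size $j\ge1$,

$$\overline{|\Delta_JF|^2}\le F_\varnothing^2\,(N^C/M)^j,\tag{24}$$

where the bar denotes the average over $J$.

Let $\psi_J$ be the same alternating sum of the vectors $\mathcal L_I^{-1}\sigma$, so that $\Delta_JF=\langle\sigma,\psi_J\rangle$. Since $\mathcal L_J=\mathcal L_I+\sum_{i\in J\setminus I}G_i$, we have

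$$\mathcal L_J\psi_J=-\sum_{i\in J}G_i\,\psi_{J\setminus i}.$$

Although $G_i$ is very large compared with $E$, disjointness of the windows gives

$$\mathcal L_J^{-1}G_i=(1-\mathcal L_J^{-1}\mathcal L_\varnothing)P_i\qquad(i\in J).$$

Use the norm $\|\psi\|_D=\|D^{1/2}\psi\|$ with $D=\lambda+xE$. Adding gaps only increases the weight in Eq. (14), so $\mathcal L_J^{-1}\mathcal L_\varnothing$ has norm at most $N^C$. Consequently

$$\|\psi_J\|_D^2\le N^C\sum_{i\in J}\|P_i\psi_{J\setminus i}\|_D^2.$$

The projections $P_i$ are mutually orthogonal in this norm, and $\psi_{J\setminus i}$ does not depend on $i$. Averaging over $i$ with the other indices fixed gains a factor $1/(M-j+1)$. We iterate $j$ times. Equations (12) and (14) bound both $\|\psi_\varnothing\|_D^2$ and $\|D^{-1/2}\sigma\|^2$ by $N^CF_\varnothing$, and Eq. (24) follows.

Fix two values $y,y'\in[\ell-W,\ell]$. By Eq. (24) and Markov's inequality, there is a set $J$ of size $j$ such that, at both values,

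$$|\Delta_IF|\le F_\varnothing\,\ell^{-|I|/7}\qquad(\varnothing\ne I\subset J).\tag{25}$$

### B. Proof of the flow equation

Fix $R\ge1$. For large $F$ define $\Theta$ by

$$\Theta'(F)=\frac{F}{\sum_{r\le R}c_rF^{-2r}},\qquad\Theta(F)=\tfrac12F^2-c_1\ln F+O(F^{-2}).$$

We first transfer Eq. (25) to $\Theta$. The polynomial

$$F(\zeta)=\sum_{I\subset J}\Delta_IF\prod_{i\in I}\zeta_i$$

takes the values $F_I$ at the vertices of the unit cube. It stays within $F_\varnothing/2$ of $F_\varnothing$ for complex $|\zeta_i|\le c\ell^{1/7}$, where $\Theta(F(\zeta))$ is analytic and $O(F_\varnothing^2)$. Up to sign, the alternating sum over vertices is the integral of $\partial_{\zeta_1}\cdots\partial_{\zeta_j}\Theta$ over the cube. Cauchy's estimate gives

$$\sum_{I\subset J}(-1)^{|I|}\,\Theta(F_I)=O\big(\ell^{1-j/7+o(1)}\big)\tag{26}$$

at both $y$ and $y'$.

For nonempty $I$, apply Eq. (17) at the lowest gap, to a large fixed order $R'$. Here $h=\nu'^{-2}=\ell^{-1+o(1)}$ is independent of $y$, and $L=y+\text{const}$ lies between $W$ and $5W$.

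Let $\tilde F$ be the truncated series in Eq. (17). As a function of $h$, the difference

$$\partial_L(\tilde F^2/2)-\sum_{r<R'}\gamma_r(L)\tilde F^{-2r}$$

is analytic and $O(L)$ for $|h|\le c/L$, and vanishes to order $R'$ at zero. It is therefore $O(L(hL)^{R'})$. Since $hL=\ell^{-2/3+o(1)}$, this error and the remainder in Eq. (17) fall below any given power of $1/\ell$ when $R'$ is large enough. Using Eq. (19) and integrating over $L$, we obtain

$$\Theta(F_I(y))-\Theta(F_I(y'))=y-y'+O\big(W\ell^{-R-1+o(1)}\big)\qquad(I\ne\varnothing).\tag{27}$$

Now take $j=7(R+2)$ and subtract the two instances of Eq. (26). Because $\sum_{I\ne\varnothing}(-1)^{|I|+1}=1$, Eq. (27) also holds for $I=\varnothing$. By Sec. III B it holds for the exact viscosity (3). Summing over consecutive intervals of length $W$ yields

$$\Theta(F(y))=y+C_\nu+O\big(y^{-R+o(1)}\big).\tag{28}$$

In particular $F^2\sim2y$. With our normalization of $\Theta$, the constant $C_\nu$ does not depend on $R$.

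It remains to differentiate. The Laplace transform (3) is analytic for $\operatorname{Re}\lambda>0$. By Eq. (11) and the antisymmetry of $B-B^*$, it is $O(y)$ on the disk $|\lambda-e^{-y}|\le e^{-y}/2$. Its first two $y$ derivatives are hence $O(y)$, and the second derivative of $\Theta(F(y))$ is $O(y^2)$. Equations (20) and (28) give

$$\Theta'(F)\,\frac{dF}{dy}=1+O\big(y^{1-R/2+o(1)}\big).$$

Since $R$ is arbitrary, taking it sufficiently large and discarding the surplus terms proves Eq. (4) at any prescribed order. This completes the proof of the theorem.

## VI. Discussion

The frictionless fluid flows to weak coupling from every bare coupling, and the perturbative $\beta$ function describes that approach to all orders. With units restored and $y=\ln(\Lambda^2\sqrt T/\lambda)$, the first terms of the viscosity are

$$F^2=\frac{T}{16\pi}\left[y+b\ln y+C+b^2\,\frac{\ln y}{y}+O\Big(\frac1y\Big)\right],\qquad b=\frac{135}{2}\ln\frac43-\frac{77}{4}=0.16854\ldots$$

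By Eq. (28), the bare viscosity and the shape of the cutoff enter the entire asymptotic series only through the constant $C$. The value $\kappa=1$ would have given $b=0$, so the correction to the $\beta$ function changes the form of this observable.

The correction also bears on the strong-coupling conjecture of Ref. [2]. The Borel–Padé approximant used there has asymptotic slope $4/\kappa$. This is about $6.03$, and no longer matches the slope $4$ required by the proposed cascade picture.

Our theorem concerns the equilibrium fluid at fixed bare viscosity, and its error constants are not claimed to be uniform as $\nu\to0$. It does not decide whether friction produces a Kolmogorov range. The coefficients $c_r$ with $r\ge2$ are defined by the limits (19), but we have not evaluated them.

## References

[1] D. Forster, D. R. Nelson, and M. J. Stephen, Phys. Rev. A **16**, 732 (1977).

[2] J. R. Mayo, *Field theory of the inverse cascade in two-dimensional turbulence*, Phys. Rev. E **72**, 056316 (2005); preprint PUPT-2140 (2004).

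[3] J. Honkonen, Yu. S. Kabrits, and M. V. Kompaniets, arXiv:nlin/0201025.

[4] L. Ts. Adzhemyan, J. Honkonen, M. V. Kompaniets, and A. N. Vasil'ev, arXiv:nlin/0407067.

[5] G. Cannizzaro and J. Kiedrowski, Stoch. Partial Differ. Equ. Anal. Comput. **12**, 247 (2024).

[6] S. Kotitsas, M. Romito, Z. Yang, and X. Zhu, arXiv:2512.04567.

[7] M. Harhoff, C. Riedel, J. Roth, and S. Schlichting, arXiv:2610.23442.

[8] G. Cannizzaro, Q. Moulard, and F. Toninelli, arXiv:2501.00344.

[9] S. Armstrong, A. Bou-Rabee, and T. Kuusi, arXiv:2404.01115.

[10] C. Landim, J. Quastel, M. Salmhofer, and H.-T. Yau, Commun. Math. Phys. **244**, 455 (2004).

[11] H.-T. Yau, Ann. Math. **159**, 377 (2004).

[12] G. Cannizzaro, D. Erhard, and F. Toninelli, Commun. Pure Appl. Math. **76**, 3044 (2023).

[13] M. Duerinckx and A. Gloria, Arch. Ration. Mech. Anal. **220**, 297 (2016).

[14] G. Cannizzaro, M. Gubinelli, and F. Toninelli, Commun. Math. Phys. **405**, 89 (2024).

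[15] R. L. Schilling, R. Song, and Z. Vondraček, *Bernstein Functions*, 2nd ed. (de Gruyter, Berlin, 2012), Chap. 6.
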